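\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\qed}{\hfill$\Box$\vspace{2mm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{A Franks-type theorem for isometry-invariant geodesics\\ on Finsler spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a Finsler sphere has finitely many prime closed geodesics, then the energy functional is perfect on the non-contractible loops of its quotient by any free isometry of prime order. No curvature, index or nondegeneracy condition is needed. Thus one invariant geodesic that is homologically visible but not required by the topology forces infinitely many closed geodesics. We deduce that a bumpy Finsler metric on $\R P^n$ with more than $2[(n+1)/2]$ non-contractible prime closed geodesics has infinitely many prime closed geodesics. Katok's metrics show that this threshold is optimal. As applications we obtain Anosov's lower bound for bumpy spheres with a free isometry of prime order $p\ge n$, and infinitely many closed geodesics for a $C^0$-open and $C^\infty$-dense set of Finsler metrics on each non-simply connected spherical space form.
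\end{abstract}

\section{Introduction and results}

Let $F$ be a smooth Finsler metric, not necessarily reversible, on the sphere $S^n$, $n\ge2$, and let $\I$ be an isometry of $F$. The $\I$-invariant geodesics are the nonconstant critical points of the energy
$$
{\cal L}(\gamma)=\int_0^1F^2(\gamma(t),\dot\gamma(t))\,dt
$$
on the Hilbert manifold $\Lambda(S^n,\I)$ of locally $H^1$ curves with $\gamma(t+1)=\I\gamma(t)$. Lu \cite{Lu} proved splitting lemmas for this functional on arbitrary Finsler manifolds. He used them to extend the theorems of Gromoll--Meyer \cite{GM} and Grove--Tanaka \cite{GT}, by which unbounded Betti numbers force infinitely many invariant geodesics. For spheres the Betti numbers are bounded, and the conclusion can fail. Katok \cite{Ka,Zi2} found Finsler metrics on $S^n$ with exactly
$$
b:=2\left[\frac{n+1}{2}\right]
$$
prime closed geodesics. They are invariant under the antipodal map and under a maximal torus of $SO(n+1)$. They are also \textsf{bumpy}, that is, all closed geodesics and their iterates are nondegenerate.

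The problem left open by the Betti number criterion is whether a metric with finitely many closed geodesics must resemble these examples. Anosov \cite{An} conjectured that there are always at least $b$ closed geodesics. Long \cite{Lo2} conjectured that their number, when finite, is also bounded above in terms of $n$. This is the counterpart of the theorem of Franks \cite{Fr} and of the Hofer--Zehnder conjecture \cite{HZ,Sh}, where one superfluous orbit forces infinitely many.

Both questions are settled for $n=2$ \cite{BL,CHHL}. In higher dimensions the sharp results known to us assume conditions on the curvature or on the Morse indices. See \cite{DLoW,GGM,LQ} for lower bounds, and \cite{CGG1,CGG2} for the Hofer--Zehnder conjecture for dynamically convex Reeb flows on spheres. Without such conditions, two non-contractible closed geodesics are known to exist on bumpy space forms \cite{LLX}; see \cite{DLiW} for degenerate metrics with fundamental group $\Z_2$. Our aim is to prove Franks-type theorems for invariant geodesics with no condition on curvature or indices.

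Throughout, \textsf{$\I$ has prime order $p$ and no fixed points}. We put $M=S^n/\langle\I\rangle$. The main examples are $\R P^n$ and the lens spaces with fundamental group $\Z_p$, with arbitrary Finsler metrics. The free loop space $\Lambda=H^1(S^1,M)$ has components $\Lambda_j$, $j\in\Z_p$, and $\Lambda(S^n,\I^j)$ is a $p$-fold covering of $\Lambda_j$. So the non-contractible closed geodesics of $M$ are the projections of the invariant geodesics. We consider the condition
\begin{description}
\item[(F)] $(M,F)$, or equivalently $(S^n,F)$, has only finitely many prime closed geodesics.
\end{description}

\noindent{\bf Notation.} Closed geodesics are identified if they differ by a shift of the parameter. We write $c^m$, $\ell(c)$, $i(c)$ and $\hat\imath(c)=\lim i(c^m)/m$ for the iterates, the length, the Morse index and the mean index of $c$. Homology and cohomology have coefficients in $\F_p$, and $P(X)$ is the Poincar\'e series of $X$ in the variable $z$. Put $\Lambda^t=\{{\cal L}<t^2\}$ and $\Lambda^t_j=\Lambda^t\cap\Lambda_j$. The critical group $C_*(c)$ is the homology of the pair $(\Lambda^{\ell(c)}\cup S^1\cdot c,\Lambda^{\ell(c)})$, and $\overline C_*(c)$ is its $S^1$-equivariant homology.

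\subsection{The general case}

We call ${\cal L}$ \textsf{perfect} on $\Lambda_j$ if $H_*(\Lambda_j^t)\to H_*(\Lambda_j)$ is injective for every $t$. Let $e=n-1$ if $n$ is odd, and $e=2n-2$ if $n$ is even.

\begin{theorem}\label{th:1.1}
Suppose that {\bf (F)} holds, and let $j\ne0$. Then ${\cal L}$ is perfect on $\Lambda_j$, and
\begin{equation}\label{e:1.1}
\sum_c\sum_{q\ge0}\dim\overline C_q(c)\,z^q=\frac1{1-z^2}+\frac{z^e}{1-z^e},
\end{equation}
where $c$ runs over all closed geodesics in $\Lambda_j$. In particular $\overline C_q(c)=0$ for odd $q$.
\end{theorem}

The geodesics in this theorem may be arbitrarily degenerate. It has consequences which can be checked on one or two of them.

\begin{corollary}\label{cor:1.2}
$(M,F)$ has infinitely many prime closed geodesics in each of the following cases:
\begin{description}
\item[(i)] some non-contractible prime closed geodesic is nondegenerate and has odd index;
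\item[(ii)] some nontrivial free homotopy class contains two different closed geodesics which are local minima of ${\cal L}$.
\end{description}
\end{corollary}

\subsection{The nondegenerate case}

\begin{theorem}\label{th:1.3}
Suppose that {\bf (F)} holds and that all iterates of the non-contractible prime closed geodesics are nondegenerate. Let $r$ be the number of non-contractible prime closed geodesics $c$, where for odd $p$ only those with $i(c^2)$ even are counted. Then $r\le b$. If no prime closed geodesic is contractible, then $r=b$.

In particular, a bumpy Finsler metric on $\R P^n$ with more than $b$ non-contractible prime closed geodesics has infinitely many prime closed geodesics.
\end{theorem}

Katok's metrics descend to $\R P^n$ and to the lens spaces, and they have $r=b$. So the bound is optimal.

\subsection{Two applications}

The first application is a case of Anosov's conjecture.

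\begin{corollary}\label{cor:1.4}
A bumpy Finsler metric on $S^n$ which admits a fixed point free isometry of prime order $p\ge n$ has at least $b$ prime closed geodesics.
\end{corollary}

\begin{corollary}\label{cor:1.5}
Let $\Gamma\ne1$ be a finite subgroup of $O(n+1)$ acting freely on $S^n$. In the space of smooth Finsler metrics on $S^n/\Gamma$ there is a $C^0$-open and $C^\infty$-dense set of metrics with infinitely many prime closed geodesics.
\end{corollary}

\subsection{Concluding remarks}

Let $\beta_j(t)$ be the dimension of the kernel of $H_*(\Lambda_j^t)\to H_*(\Lambda_j)$. The proofs rest on the inequality
\begin{equation}\label{e:1.2}
\beta_0(pt)\ \ge\ \beta_0(t)+\sum_{j\ne0}\beta_j(t).
\end{equation}
Under {\bf (F)} the function $\beta_0$ is bounded, so the last sum has to vanish on arbitrarily long intervals.

Smith inequalities were brought to problems of this kind by Shelukhin \cite{Sh}. The idea of spreading the maximum of a bounded rank over long intervals is taken from \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}. A count of temporary classes which is monotone under doubling is used in \cite{OA,CDZ} for Riemannian metrics, where it depends on reversibility. The new point in (\ref{e:1.2}) is the gain coming from the non-contractible components. The boundedness of $\beta_0$ comes from Proposition~\ref{prop:2.4}, a sublinear form of the resonance theorem of \cite{HR} and of the filling estimates of \cite{BMW,OA,CDZ}. We prove it because we need it for Finsler metrics, for all primes and on quotients.

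We do not prove the conjectures of Anosov and Long in full. Theorem~\ref{th:1.3} does not bound the number of contractible prime closed geodesics. When such geodesics exist, it does not exclude $r<b$.

\vspace{2mm}
\noindent{\bf Organization of this paper}. Theorem~\ref{th:1.1} is proved in Section~\ref{sec:2}, Theorem~\ref{th:1.3} in Section~\ref{sec:3}, and the corollaries in Section~\ref{sec:4}. Section~\ref{sec:5} contains the proof of Proposition~\ref{prop:2.4}.

\section{Proof of Theorem~\ref{th:1.1}}\label{sec:2}

\subsection{Basic facts}

Let $G\subset S^1$ be the subgroup of order $p$, acting on loops by rotation. The $p$-th iterate of every loop in $M$ is contractible. Hence $p$-fold iteration identifies
\begin{equation}\label{e:2.1}
\Lambda\cong(\Lambda_0)^G,\qquad \Lambda^t\cong(\Lambda_0^{pt})^G .
\end{equation}
Under {\bf (F)} the lengths of closed geodesics form a discrete set. For small $\varepsilon$ the cohomology of $(\Lambda^{t+\varepsilon},\Lambda^{t-\varepsilon})$ is the direct sum of the local contributions of the critical circles of length $t$. The same holds equivariantly, and the decomposition is compatible with restriction to fixed sets.

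The next lemma is the standard iteration theory. See \cite{Bo} and \cite[Chapters 10, 12]{Lo1} for the indices, and \cite{GM,Ra,BL} and \cite[Theorems 1.7, 1.12]{Lu} for the critical groups.

\begin{lemma}\label{lem:2.1}
Assume {\bf (F)} and let $c$ be a closed geodesic.
\begin{description}
\item[(i)] $C_q(c)=0$ unless $\hat\imath(c)-n+1\le q\le\hat\imath(c)+n$. Moreover $|i(c)-\hat\imath(c)|\le n-1$.
\item[(ii)] The total dimension of $C_*(c^m)$ is bounded independently of $m$.
\item[(iii)] There is $N\ge1$ such that for $k\equiv1\pmod N$ the group $C_*(c^k)$ is isomorphic to $C_*(c)$ shifted by an even degree.
\end{description}
\end{lemma}

In (iii) one takes $N$ even and divisible by the order of every root of unity which is an eigenvalue of the linearized Poincar\'e map. Then $c$ and $c^k$ have the same nullity, and iteration identifies their characteristic submanifolds. The additional negative directions form a bundle with a fibrewise $\Z_k$-action without nonzero fixed vectors. As $k$ is odd, this bundle is orientable of even rank, and (iii) is its Thom isomorphism.

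Let $u$ be a generator of $H^2(G;\F_p)$. We use Smith theory in the following form; cf. \cite[Chapter VII]{Br}.

\begin{lemma}\label{lem:2.2}
Let $Q$ be a bounded below cochain complex of $\F_p[G]$-modules with $\dim H^*(Q)<\infty$. Then $\dim H^q(G;Q)\le\dim H^*(Q)$ for all $q$. If equality holds for all large $q$, then $H^*(G;Q)$ has no $u$-torsion and maps onto $H^*(Q)$.
\end{lemma}

\noindent{\bf Proof}. Consider the spectral sequence $H^*(G;H^*(Q))\Rightarrow H^*(G;Q)$. For a finite dimensional module $V$ we have $\dim H^k(G;V)\le\dim V$, with equality only if the action is trivial. This gives the inequality. In the case of equality $E_2=H^*(G;\F_p)\otimes H^*(Q)$. A first nonzero differential would be $u$-linear, hence nonzero in arbitrarily large degrees. So the spectral sequence degenerates. \qed

A sublevel set $X$ of ${\cal L}$ is $G$-homotopy equivalent to a finite dimensional manifold of broken geodesics. So the localization theorem applies, and for large $q$ it gives
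\begin{equation}\label{e:2.2}
H^q_G(X)\cong H_G^q(X^G)\cong H^*(X^G).
\end{equation}
With Lemma~\ref{lem:2.2} this yields the Smith inequality $\dim H^*(X^G)\le\dim H^*(X)$.

\begin{lemma}\label{lem:2.3}
Let $j\ne0$. For $S^1$-invariant pairs $(X,Y)$ in $\Lambda_j$ there are natural isomorphisms
$$
H^q(X,Y)\cong H^q_{S^1}(X,Y)\oplus H^{q-1}_{S^1}(X,Y).
$$
\end{lemma}

\noindent{\bf Proof}. The evaluation $\gamma\mapsto\gamma(0)$ sends each fibre of the circle bundle $X\times ES^1\to X\times_{S^1}ES^1$ to a loop of class $j$. Hence the generator of $H^1(M)$ pulls back to a class which is nonzero on the fibres. Apply the Leray--Hirsch theorem. \qed

The proof of the following result is postponed to Section~\ref{sec:5}. It does not use {\bf (F)}.

\begin{proposition}\label{prop:2.4}
There are $\lambda\ge0$ and a function $\epsilon(q)=o(q)$ with finite values such that for all $j$, $q$ and $t$:
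\begin{description}
\item[(i)] a class in $H_q(\Lambda_j^t)$ which vanishes in $\Lambda_j$ vanishes in $\Lambda_j^{t+\epsilon(q)}$;
\item[(ii)] the map $H_q(\Lambda_j^t)\to H_q(\Lambda_j)$ is zero for $t<\lambda q-\epsilon(q)$ and onto for $t>\lambda q+\epsilon(q)$.
\end{description}
\end{proposition}

Under {\bf (F)} the persistence module $t\mapsto H_q(\Lambda_j^t)$ is a direct sum of interval modules, called \textsf{bars} of degree $q$. The number of finite bars containing $t$ is $\beta_j(t)$. The infinite bars correspond to a basis of $H_*(\Lambda_j)$.

\begin{lemma}\label{lem:2.5}
Assume {\bf (F)}. Then each $\beta_j$ is bounded, $\lambda>0$, and every infinite bar of degree $q$ is born at a level $\lambda q+O(1)$.
\end{lemma}

\noindent{\bf Proof}. A bar of degree $q>n$ is born at the length of a closed geodesic $c$ with $C_q(c)\ne0$. If it is finite, it ends at the length of one with $C_{q+1}\ne0$. By Lemma~\ref{lem:2.1}(i) each such endpoint has the form $\lambda_cq+O(1)$, where $\lambda_c=\ell(c)/\hat\imath(c)$ belongs to a finite set of positive numbers. For large $q$, Proposition~\ref{prop:2.4} shows that the two ends of a finite bar have the same $\lambda_c$, and that $\lambda_c=\lambda$ for an infinite bar. Infinite bars of arbitrarily large degree exist by Proposition~\ref{prop:2.6} below. In each of the remaining degrees the finite bars have length at most $\epsilon(q)$.

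So the lengths of all finite bars are bounded. By Lemma~\ref{lem:2.1}(ii), an interval of bounded length contains a bounded number of births. Hence $\beta_j$ is bounded. \qed

\subsection{The round metric}

Let $Q_n$ be the complex quadric of oriented great circles in $S^n$. It has real dimension $2n-2$, its cohomology lies in even degrees, and its total Betti number is $b$. For the Morse theory of the round metric used below, compare \cite{Zi1}.

\begin{proposition}\label{prop:2.6}
\begin{description}
\item[(i)] For $j\ne0$ the Poincar\'e series of $H^*_{S^1}(\Lambda_j)$ is the right side of {\rm(\ref{e:1.1})}.
\item[(ii)] $\displaystyle P(\Lambda_0)=P(M)+(1+z)P(Q_n)\sum_{m\ge1}z^{(2m-1)(n-1)}$.
\item[(iii)] The map $H^*_G(\Lambda_0)\to H^*(\Lambda_0)$ is onto.
\end{description}
\end{proposition}

\noindent{\bf Proof}. Let $M_0$ be the quotient of $S^n$ by the scalar $e^{2\pi\sqrt{-1}/p}$. Here $n$ is odd if $p$ is odd, and then $S^n\subset\C^{(n+1)/2}$. Obstruction theory gives a smooth map $M_0\to M$ which is an isomorphism on $\pi_1$. Its lift is an equivariant map between $n$-spheres with free $\Z_p$-actions, so its degree is prime to $p$. Comparing Serre spectral sequences, we see that the induced $S^1$-map of free loop spaces is an isomorphism in homology. We may therefore take $M=M_0$ and use the round metric whose great circles have length $1$.

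Its critical manifolds are nondegenerate, and they are as follows.
\begin{itemize}
\item In $\Lambda_0$ there are the constant loops and, for each length $m=1,2,\dots$, a copy of the unit tangent bundle $SM$, of index $(2m-1)(n-1)$.
\item If $p=2$, then $\Lambda_1$ contains for each length $m+\frac12$, $m\ge0$, a copy of $SM$, of index $2m(n-1)$.
\item If $p$ is odd and $j\ne0$, then $\Lambda_j$ contains for each $\theta\in j/p+\Z$ a copy of $M$, formed by the arcs $s\mapsto e^{2\pi\sqrt{-1}\theta s}x$ of length $|\theta|$. Ordered by length, these have indices $k(n-1)$, $k=0,1,\dots$.
\end{itemize}
All negative bundles are orientable over $\F_p$, because for odd $p$ the critical manifolds have fundamental group $\Z_p$. We have $P(SM)=(1+z)P(Q_n)$ and $P(M)=1+z+\dots+z^n$.

Let $j\ne0$. By Lemma~\ref{lem:2.3} every critical manifold in $\Lambda_j$ contributes to $H^*_{S^1}$ in even degrees only. So all connecting homomorphisms vanish, and summing the contributions gives (i). By Lemma~\ref{lem:2.3} again, the round energy is perfect on $\Lambda_j$. Thus for irrational $t>0$,
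$$
\sum_{j\ne0}\dim H^*(\Lambda_j^t)=2b([pt]-[t]).
$$
The Morse inequalities say that
$$
\Delta(t):=n+1+2b[t]-\dim H^*(\Lambda_0^t)\ge0 .
$$
The Smith inequality and (\ref{e:2.1}) give $\Delta(pt)\le\Delta(t)$. Since $\Delta(t)=0$ for $t<1$, we get $\Delta\equiv0$. This proves (ii). It also shows that the Smith inequality for $\Lambda_0^t$ is an equality, so $H_G^*(\Lambda_0^t)\to H^*(\Lambda_0^t)$ is onto by Lemma~\ref{lem:2.2}. The connectivity of $(\Lambda_0,\Lambda_0^t)$ tends to infinity with $t$, and (iii) follows. \qed

\subsection{Completing the proof of Theorem~\ref{th:1.1}}

We return to a metric satisfying {\bf (F)}. By duality, $\beta_j(t)$ is the codimension of the image of $H^*(\Lambda_j)$ in $H^*(\Lambda_j^t)$.

\begin{proposition}\label{prop:2.7}
The inequality {\rm(\ref{e:1.2})} holds for all $t>0$. If it is an equality, then $X=\Lambda_0^{pt}$ has the following properties.
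\begin{description}
\item[(i)] $\dim H^*(X)=\dim H^*(X^G)$, and $H^*_G(X)\to H^*(X)$ is onto.
\item[(ii)] If the restriction of $\xi\in H_G^*(X)$ to $X^G$ extends over $(\Lambda_0)^G$, then the image of $\xi$ in $H^*(X)$ extends over $\Lambda_0$.
\end{description}
\end{proposition}

\noindent{\bf Proof}. By Proposition~\ref{prop:2.6}(iii) there are homogeneous classes $\xi_1,\dots,\xi_k\in H_G^*(\Lambda_0)$ whose images in $H^*(X)$ form a basis of the image of $H^*(\Lambda_0)$. Let $W$ be the graded vector space on these generators, with zero differential and trivial $G$-action. The classes define a morphism $\phi:W\to C^*(X)$ in the derived category of $\F_p[G]$. Its cone $Q$ satisfies $\dim H^*(Q)=\beta_0(pt)$.

Let $q$ be large and consider
$$
\phi^q:H^q(G;W)\longrightarrow H^q_G(X)\cong H^*(X^G).
$$
Let $I'\subset H^*(X^G)$ consist of the classes which extend over $(\Lambda_0)^G$. The image of $\phi^q$ lies in $I'$, because the $\xi_i$ are defined on all of $\Lambda_0$. By (\ref{e:2.1}) the codimension of $I'$ is $\sum_j\beta_j(t)$. Hence
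$$
\sum_{j\in\Z_p}\beta_j(t)\le\dim{\rm Coker}\,\phi^q\le\dim H^q(G;Q)\le\beta_0(pt),
$$
which is (\ref{e:1.2}).

Suppose that equality holds. Then for all large $q$ the image of $\phi^q$ is $I'$, and $H^q_G(X)\to H^q(G;Q)$ is onto. By exactness $\phi^q$ is injective for large $q$. So $\dim H^q_G(X)=k+\beta_0(pt)=\dim H^*(X)$, and (i) follows from (\ref{e:2.2}) and Lemma~\ref{lem:2.2}.

For $\xi$ as in (ii) and large $m$, the class $u^m\xi$ lies in the image of $\phi$. Thus the image of $\xi$ in $H^*(G;Q)$ is $u$-torsion, and it is zero by Lemma~\ref{lem:2.2}. So $\xi$ is an $H^*(G;\F_p)$-linear combination of the $\xi_i|_X$, which proves (ii). \qed

By Lemma~\ref{lem:2.5} the step function $\beta_0$ attains its maximum $\beta_{\max}$. It does so on an open interval $J_0\subset(0,\infty)$ containing no length of a closed geodesic. Put $J_K=p^KJ_0$. By (\ref{e:1.2}) and induction on $K$,
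\begin{equation}\label{e:2.3}
\beta_0(t)=\beta_{\max}\quad\hbox{and}\quad\beta_j(t)=0\qquad\hbox{for }t\in J_K,\ K\ge0,\ j\ne0 .
\end{equation}
In particular (\ref{e:1.2}) is an equality for these $t$.

Let $c\in\Lambda_j$, $j\ne0$, be a closed geodesic, and let $N$ be as in Lemma~\ref{lem:2.1}(iii). The lengths of the intervals $J_K$ tend to infinity. So there is $k\equiv1\pmod{pN}$ such that $t=k\ell(c)$ lies in some $J_K$. Note that $c^k\in\Lambda_j$.

By (\ref{e:2.3}) and Lemma~\ref{lem:2.3}, the maps $H^*_{S^1}(\Lambda_j)\to H^*_{S^1}(\Lambda_j^{t\pm\varepsilon})$ are onto. Hence $H^*_{S^1}(\Lambda_j^{t+\varepsilon},\Lambda_j^{t-\varepsilon})$ is a subquotient of $H^*_{S^1}(\Lambda_j)$. By Proposition~\ref{prop:2.6}(i) it vanishes in odd degrees, and so does $\overline C_*(c^k)$. By Lemma~\ref{lem:2.3} the Poincar\'e polynomial of $C_*$ is $1+z$ times that of $\overline C_*$, both for $c$ and for $c^k$. Lemma~\ref{lem:2.1}(iii) now shows that $\overline C_*(c)$ vanishes in odd degrees.

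This holds for every $c$ in $\Lambda_j$. Therefore all connecting homomorphisms in the $S^1$-equivariant cohomology of the filtration of $\Lambda_j$ vanish. Proposition~\ref{prop:2.6}(i) gives (\ref{e:1.1}), and Lemma~\ref{lem:2.3} shows that ${\cal L}$ is perfect on $\Lambda_j$. \qed

\section{Proof of Theorem~\ref{th:1.3}}\label{sec:3}

Let $c_1,\dots,c_h$ be all the non-contractible prime closed geodesics, and put $\gamma_k=c_k^p$. The contractible iterates of $c_k$ are the geodesics $\gamma_k^m$. Call such an iterate \textsf{good} if its negative bundle over the critical circle is orientable over $\F_p$. In this case $C_*(\gamma_k^m)$ has one generator in each of the degrees $i(\gamma_k^m)$ and $i(\gamma_k^m)+1$. Otherwise it is zero.

For $p=2$ every iterate is good. For odd $p$ the condition is that $i(\gamma_k^m)-i(c_k)$ is even \cite{Ra}. By Theorem~\ref{th:1.1} each $i(c_k)$ is even. So for odd $p$ the good iterates are those of even index, that is, those for which $m$ is odd or $i(c_k^2)$ is even.

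The iterates $c_k^m$ with $m\equiv1\pmod{2p}$ are non-contractible and have nonzero critical groups. By Theorem~\ref{th:1.1} they give rise to infinite bars. Lemma~\ref{lem:2.5} then implies
\begin{equation}\label{e:3.1}
\ell(\gamma_k)=\lambda\,\hat\imath(\gamma_k),\qquad k=1,\dots,h .
\end{equation}
We complete the proof in four steps.

\vspace{2mm}
\noindent{\bf Step 1}. \textsf{The infinite bars of $\Lambda_0$ born in $J_K$}.

\begin{lemma}\label{lem:3.1}
For $t\in J_K$, the number of infinite bars of $\Lambda_0$ of degree $q$ born at $t$ equals $\sum\dim C_q(\gamma_k^m)$, the sum being over the iterates of length $t$.
\end{lemma}

\noindent{\bf Proof}. Put $X_\pm=\Lambda_0^{t\pm\varepsilon}$, and let $I_\pm$ be the image of $H^*(\Lambda_0)$ in $H^*(X_\pm)$. The infinite bars born at $t$ are counted by $S={\rm Ker}(I_+\to I_-)$. Write $H^*(X_+,X_-)=A\oplus B$, where $A$ is contributed by the iterates of $c_1,\dots,c_h$ and $B$ by the other critical circles. We claim:
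\begin{description}
\item[(a)] the $A$-component of the connecting map $H^*(X_-)\to A\oplus B$ is zero;
\item[(b)] the image of $A$ in $H^*(X_+)$ lies in $I_+$;
\item[(c)] $\dim A=\dim S$.
\end{description}
By (a) and (b), $A$ embeds in $S$. By (c) the embedding is an isomorphism. So the claim implies the lemma.

We use induction on $K$. The case $K=0$ is trivial. Suppose that the claim holds at $t\in J_K$. The same three statements hold in each $\Lambda_j$, $j\ne0$, by Theorem~\ref{th:1.1}; there $B=0$. Now let $X_\pm$, $A$, $B$, $S$ refer to the level $pt$. By (\ref{e:2.1}), statements (a)--(c) hold for the fixed sets $X^G_-\subset X^G_+\subset(\Lambda_0)^G$. Write $A'$ and $S'$ for the corresponding spaces. By (\ref{e:2.3}), both $X_+$ and $X_-$ have the properties listed in Proposition~\ref{prop:2.7}.

Let ${\cal A}$ be the summand of $H_G^*(X_+,X_-)$ contributed by the iterates of $c_1,\dots,c_h$. Their critical circles are nondegenerate and pointwise fixed by $G$. So ${\cal A}\cong H^*(G;\F_p)\otimes A$ by the Thom isomorphism. It follows that ${\cal A}$ maps onto $A$. By localization it also embeds in $H^*(G;\F_p)\otimes A'$, and $\dim A=\dim A'$.

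The ${\cal A}$-component of the connecting map on $H_G^*(X_-)$ vanishes after restriction to the fixed sets. Hence it vanishes. Since $H^*_G(X_-)\to H^*(X_-)$ is onto, this gives (a).

To prove (b), lift a class of $A$ to ${\cal A}$, and let $\xi$ be its image in $H_G^*(X_+)$. The restriction of $\xi$ to $X_+^G$ extends over $(\Lambda_0)^G$, by (b) for the fixed sets. Now apply Proposition~\ref{prop:2.7}(ii).

Finally, $H^*(X_\pm)$ and $H^*(X_\pm^G)$ have the same dimension. Their subspaces of extendable classes have the same codimension $\beta_{\max}$. So $\dim S=\dim S'=\dim A'=\dim A$, which is (c). \qed

\noindent{\bf Step 2}. \textsf{A counting formula}. Let $s$ be the number of good iterates $\gamma_k^m$ of index at most $n-1$, and $s'$ the number of those of index $n$. We show that
\begin{equation}\label{e:3.2}
r+2s+s'=b+2 .
\end{equation}
The argument uses a common index jump; cf. \cite{Lo1,DLoW}. All iterates of $\gamma_k$ are nondegenerate, so Bott's formula takes the form
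\begin{equation}\label{e:3.3}
i(\gamma_k^m)=m\,\hat\imath(\gamma_k)+\sum_l\sigma_{kl}\bigl(1-2\{m\theta_{kl}\}\bigr).
\end{equation}
Here the sum is finite, the $\sigma_{kl}$ are integers, the $\theta_{kl}$ are irrational, and $\{\cdot\}$ is the fractional part.

Fix $m_0$ with $m_0\hat\imath(\gamma_k)>2n+1$ for all $k$. For $\delta>0$ consider the numbers $T$ for which
$$
\frac{T}{2\ell(\gamma_k)},\qquad\frac{T\theta_{kl}}{\ell(\gamma_k)},\qquad\frac{T}{2(n-1)\lambda}
$$
all lie within $\delta$ of integers. By the recurrence of linear flows on tori, this set has bounded gaps. So we can choose such a $T$ in the middle third of $J_K$, with $K$ as large as we wish. Let $m_k$ be the even integer nearest to $T/\ell(\gamma_k)$, and let $d$ be the multiple of $2(n-1)$ nearest to $T/\lambda$. For small $\delta$, (\ref{e:3.1}), (\ref{e:3.3}) and Lemma~\ref{lem:2.1}(i) give
$$
|i(\gamma_k^{m_k})-d|\le n-1,\qquad i(\gamma_k^{m_k\pm m})=d\pm i(\gamma_k^m)\quad(1\le m\le m_0).
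$$
For $m>m_0$ we have $i(\gamma_k^m)>n$ and $|i(\gamma_k^{m_k\pm m})-d|>n$.

Let $E$ be the set of infinite bars of $\Lambda_0$ with degree in $[d-n+1,d+n]$. In Proposition~\ref{prop:2.6}(ii), the term with $2m(n-1)=d$ contributes $2b$ to this range, and each of the two neighbouring terms contributes $2$. Hence $\sharp E=2b+4$.

By Lemma~\ref{lem:2.5} these bars are born within a bounded distance of $T$, and so in $J_K$. We can therefore count them by Lemma~\ref{lem:3.1}. Since $m_k$ is even, exactly $r$ of the iterates $\gamma_k^{m_k}$ are good, and they contribute $2r$. The iterates $\gamma_k^{m_k\pm m}$ are good exactly when $\gamma_k^m$ is. Such a pair contributes $4$ if $i(\gamma_k^m)\le n-1$, contributes $2$ if $i(\gamma_k^m)=n$, and contributes nothing otherwise. Thus $\sharp E=2r+4s+2s'$, which is (\ref{e:3.2}).

\vspace{2mm}
\noindent{\bf Step 3}. \textsf{Proving $r\le b$}. By (\ref{e:3.2}) it suffices to show that $s\ge1$.

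Let $p=2$, and let $c$ be a shortest non-contractible closed geodesic. It is prime and $i(c)=0$. By Bott's formula, $i(c^2)$ is the index of the second variation on the antiperiodic normal fields along $c$. This form is nonnegative on the fields vanishing at the endpoints, because $i(c)=0$. These fields form a subspace of codimension $n-1$. Hence $i(c^2)\le n-1$, and $s\ge1$.

Let $p$ be odd. Then $n$ is odd and $s'=0$. Suppose that $s=0$. By Step 2 every bar in $E$ is then born at one of the levels $m_k\ell(\gamma_k)$. Let $\ell_0$ be the least length of a closed geodesic. For small $\delta$ these levels lie in $(T-\ell_0/4,T+\ell_0/4)$.

We use the Goresky--Hingston product $\circledast$, of degree $n-1$, on the cohomology $H^*(\Lambda,M)$ relative to the constant loops. It has the following properties \cite{GH}; see \cite{HR} for Finsler metrics.
\begin{itemize}
\item If $\xi$ vanishes on $(\Lambda^a,M)$ and $\eta$ vanishes on $(\Lambda^{a'},M)$, then $\xi\circledast\eta$ vanishes on $(\Lambda^t,M)$ for $t<a+a'$.
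\item Restriction to the based loop space is multiplicative.
\item In the based loop space $\Omega S^n$, the product of two nonzero homogeneous classes of positive degree is nonzero.
\end{itemize}
The contractible based loops in $M$ form $\Omega S^n$, and the products agree under this identification. For odd $n$, Proposition~\ref{prop:2.6}(ii) reads $P(\Lambda_0)=P(M)P(\Omega S^n)$. So the Serre spectral sequence of $\Lambda_0\to M$ degenerates, and $H^*(\Lambda_0)\to H^*(\Omega S^n)$ is onto.

Choose $\xi\in H^{d-n+1}(\Lambda_0,M)$ and $\eta\in H^{n-1}(\Lambda_0,M)$ with nonzero restrictions to $\Omega S^n$. Then $\xi\circledast\eta\in H^{d+n-1}(\Lambda_0)$ is nonzero. No bar of $E$ is born below $T-\ell_0/4$, so $\xi$ vanishes below that level. The class $\eta$ vanishes below $\ell_0$. Hence $\xi\circledast\eta$ vanishes on $\Lambda_0^{T+\ell_0/4}$. But all bars of $E$ are born below $T+\ell_0/4$, so restriction to this sublevel set is injective in degree $d+n-1$. This contradiction shows that $s\ge1$.

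\vspace{2mm}
\noindent{\bf Step 4}. \textsf{The case of equality}. Suppose that no prime closed geodesic is contractible. By Lemma~\ref{lem:3.1} all critical groups of $\Lambda_0$ at levels in $J_K$ are then used up by infinite bars. So no finite bar has an endpoint in $J_K$. The lengths of the finite bars are bounded, as shown in the proof of Lemma~\ref{lem:2.5}. Hence $\beta_{\max}=0$, and ${\cal L}$ is perfect on $\Lambda_0$. By Proposition~\ref{prop:2.6}(ii),
$$
\sum_{\gamma_k^m\ {\rm good}}z^{i(\gamma_k^m)}=P(Q_n)\sum_{m\ge1}z^{(2m-1)(n-1)}=z^{n-1}+O(z^{n+1}).
$$
Thus $s=1$ and $s'=0$, and (\ref{e:3.2}) gives $r=b$. \qed

\section{Proofs of Corollaries~\ref{cor:1.2}, \ref{cor:1.4} and \ref{cor:1.5}}\label{sec:4}

\noindent{\bf Proof of Corollary~\ref{cor:1.2}}. Assume {\bf (F)}. A nondegenerate prime closed geodesic $c$ has $\overline C_{i(c)}(c)\ne0$. An isolated local minimum has $\overline C_0\ne0$. But the right side of (\ref{e:1.1}) is an even series with constant term $1$. \qed

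\noindent{\bf Proof of Corollary~\ref{cor:1.4}}. We may assume {\bf (F)}. The quotient metric on $M$ is bumpy, and distinct prime closed geodesics of $M$ have distinct lifts. If none of them is contractible, Theorem~\ref{th:1.3} gives at least $b$ of them. A contractible one has $p$ distinct lifts to $S^n$. Together with the lift of a shortest non-contractible closed geodesic, these give $p+1\ge b$ prime closed geodesics. \qed

\noindent{\bf Proof of Corollary~\ref{cor:1.5}}. Choose $\I\in\Gamma$ of prime order $p$, and lift all metrics to $M=S^n/\langle\I\rangle$. Let ${\cal U}$ be the set of metrics with the following property: for some $j\ne0$ and $a<a'$, a class in $H_*(\Lambda_j^a)$ is nonzero in $\Lambda_j^{a'}$ and zero in $\Lambda_j$. By Theorem~\ref{th:1.1} every metric in ${\cal U}$ has infinitely many prime closed geodesics.

Suppose that $\kappa^{-1}F\le F'\le\kappa F$ with $\kappa^2a<a'$. Then
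$$
\Lambda_j^a(F)\subset\Lambda_j^{\kappa a}(F')\subset\Lambda_j^{a'/\kappa}(F')\subset\Lambda_j^{a'}(F).
$$
Hence ${\cal U}$ is $C^0$-open.

Irreversible bumpy metrics are $C^\infty$-dense \cite{RT}. Let $F\notin{\cal U}$ be one of them, so that ${\cal L}$ is perfect on each $\Lambda_j$, $j\ne0$. Let $c$ be a non-contractible prime closed geodesic in $M$. Each $c^m$ with $m\equiv1\pmod{2p}$ gives an infinite bar of degree $i(c^m)$ born at $m\ell(c)$. Proposition~\ref{prop:2.4}(ii) then implies
\begin{equation}\label{e:4.1}
\ell(c)=\lambda\,\hat\imath(c).
\end{equation}
By \cite{LLX}, a bumpy irreversible metric on $S^n/\Gamma$ has two distinct closed geodesics $c,c'$ in the free homotopy class of $\I$. They lift to non-contractible closed geodesics in $M$, so both satisfy (\ref{e:4.1}).

Their velocity curves are disjoint in the unit tangent bundle. Let $\chi$ be a smooth $0$-homogeneous function which equals $1$ near the first and $0$ near the second. For small $\delta\ne0$, $(1+\delta\chi)F$ is a Finsler metric. It still has $c$ and $c'$ as nondegenerate closed geodesics, with the same mean indices, but now the two ratios $\ell/\hat\imath$ differ. This persists for nearby metrics. So all nearby bumpy metrics violate (\ref{e:4.1}) and belong to ${\cal U}$. \qed

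\section{Proof of Proposition~\ref{prop:2.4}}\label{sec:5}

In this section the superscript $t$ refers to curves of \textsf{length} less than $t$. Reparametrization shows that these sets have the same homology as the energy sublevel sets; cf. \cite[\S2]{GH}. We say that an identity between homology classes holds \textsf{at level $t$} if it holds in that sublevel set. The constants $O(1)$ depend only on the metric and on choices made once and for all.

Let $\Omega$ be the space of $H^1$ loops in $S^n$ based at a point $o$. Its Pontryagin ring is $\F_p[U]$, where $U$ has degree $n-1$ and is represented by a family of loops $\omega_\sigma$, $\sigma\in S^{n-1}$. Let $R$ and $L$ denote right and left multiplication by this cycle. Both raise levels by $O(1)$. Put
$$
\tau_k=\inf\{t\,|\,U^k\hbox{ comes from }H_*(\Omega^t)\}.
$$
Then $\tau_0=0$ and $\tau_{k+l}\le\tau_k+\tau_l$. Hence $\lambda:=\lim\tau_k/(k(n-1))$ exists.

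Let $D(q)\in[0,\infty]$ be the infimum of the numbers $a\ge0$ with the following property: for every $t$, each class of degree at most $q$ in $H_*(\Omega^t)$ which vanishes in $\Omega$ vanishes at level $t+a$. Thus $D(q)=0$ for $q<0$.

\vspace{2mm}
\noindent{\bf Step 1}. \textsf{A Wang sequence with control of lengths}. Filter $\Omega\times\Omega$ by the sum of the lengths. Let $y\in H_*((\Omega\times\Omega)^t)$ be mapped to zero in $H_*(\Omega^t)$ by concatenation. We claim that there is a class $w$ at level $t+O(1)$ with
\begin{equation}\label{e:5.1}
y=\pm(R\times1)w\pm(1\times L)w\qquad\hbox{at level }t+O(1).
\end{equation}

The evaluation $\pi:\Omega\to S^n$, $\gamma\mapsto\gamma(1/2)$, has fibre $\Omega\times\Omega$. Cover $S^n$ by two enlarged hemispheres $O_\pm$, with $o$ the centre of $O_+$. Inserting a meridian arc and its reverse at time $1/2$ identifies $\pi^{-1}(O_\pm)$ with $O_\pm\times\Omega\times\Omega$ up to fibre homotopy. All maps and homotopies involved raise lengths by $O(1)$. Over the equator the transition map is
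$$
g(\sigma,\alpha,\alpha')=(\alpha\,\omega_\sigma,\ \omega_\sigma^{-1}\alpha').
$$
Apply the Mayer--Vietoris sequence of this cover of $\Omega^t$ to the pair $(y,0)$. Up to a bounded rise of level, $(y,0)$ is the image of a class $1\times w_0+[S^{n-1}]\times w$, written in the trivialization over $O_-$. The second component gives $w_0=0$, and the first gives $y=g_*([S^{n-1}]\times w)$. The diagonal of $S^{n-1}$ is homotopic to the sum of the two axis inclusions, and the family $\omega_\sigma^{-1}$ represents $-U$. This proves (\ref{e:5.1}).

\vspace{2mm}
\noindent{\bf Step 2}. \textsf{$D(q)$ is finite and $D(q)=O(\log q)$}. For $\xi\in H^*(\Omega,\Omega^a)$ there is a natural slant product
$$
H_*((\Omega\times\Omega)^t)\to H_*(\Omega^{t-a}),\qquad w\mapsto\xi/w .
$$
Indeed, $(\Omega\times\Omega)^t$ lies in the union of the open sets $\Omega^a\times\Omega$ and $\Omega\times\Omega^{t-a}$. By excision its homology maps to $H_*(\Omega,\Omega^a)\otimes H_*(\Omega^{t-a})$, and we evaluate $\xi$ on the first factor.

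Choose $\xi_k\in H^{k(n-1)}(\Omega,\Omega^{\tau_k})$ with $\xi_k(U^k)=1$, and choose representatives $U_k\in H_*(\Omega^{\tau_k+1})$ of $U^k$. Let $x\in H_q(\Omega^t)$ vanish in $\Omega$. Apply Step 1 to $y=x\times1-1\times x$, and set
$$
x_k=\xi_k/w\in H_{q-(k+1)(n-1)}\bigl(\Omega^{t-\tau_k+O(1)}\bigr).
$$
The slant product of (\ref{e:5.1}) with $\xi_0$ gives
\begin{equation}\label{e:5.2}
x=\pm U_1x_0\qquad\hbox{at level }t+O(1).
\end{equation}
As $\F_p[U]$ is a domain, $x_0$ vanishes in $\Omega$. Hence $D(q)\le D(q-n+1)+O(1)$, and $D$ is finite.

For $k\ge1$ we have $\xi_k/y=0$, because $x$ vanishes in $\Omega$. So (\ref{e:5.1}) gives
$$
(R^*\xi_k)/w=\pm Ux_k\qquad\hbox{at level }t-\tau_k+O(1).
$$
Since $\tau_k\le\tau_{k-1}+\tau_1$, both $R^*\xi_k$ and $\xi_{k-1}$ are defined relative to $\Omega^a$ for some $a=\tau_k-O(1)$. Up to sign they agree in $H^*(\Omega)$. Their difference is therefore the coboundary of a class on $\Omega^a$. It vanishes on $H_*(\Omega,\Omega^{a'})$ if $a'<a-D(k(n-1))$, because the boundary of such a relative class is zero at level $a$. Thus
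\begin{equation}\label{e:5.3}
x_{k-1}=\pm Ux_k\qquad\hbox{at level }t-\tau_k+D(k(n-1))+O(1).
\end{equation}
By the definition of $D$ we also have
\begin{equation}\label{e:5.4}
U_kU=U_{k+1}\qquad\hbox{at level }\tau_k+D((k+1)(n-1))+O(1).
\end{equation}
Multiply (\ref{e:5.3}) by $U_k$ on the left, and (\ref{e:5.4}) by $x_k$ on the right. This gives
$$
U_kx_{k-1}=\pm U_{k+1}x_k\qquad\hbox{at level }t+D((k+1)(n-1))+O(1).
$$
For $1\le k<m$ all these identities hold at one common level, so the errors do not accumulate. With (\ref{e:5.2}) we obtain
$$
x=\pm U_mx_{m-1}\qquad\hbox{at level }t+D(m(n-1))+O(1).
$$
The class $x_{m-1}$ vanishes in $\Omega$ and has degree $q-m(n-1)$. Therefore $x$ vanishes at level
$$
t+\max\{D(m(n-1)),\,D(q-m(n-1))\}+O(1).
$$
Taking $m=[q/(2n-2)]$ we get $D(q)\le D([q/2]+n)+O(1)$ for large $q$. Hence $D(q)=O(\log q)$.

\vspace{2mm}
\noindent{\bf Step 3}. \textsf{Passing to free loops}. Let $V=(V_q^t)$ be a graded persistence module with direct limit $V^\infty$. Call it \textsf{pure} if it has properties (i) and (ii) of Proposition~\ref{prop:2.4}, with our $\lambda$ and some $\epsilon(q)=o(q)$. By Step 2 and the definition of $\lambda$, the module $H_*(\Omega^t)$ is pure. Purity is not affected by bounded shifts of levels or degrees.

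If two of the three modules in a long exact sequence are pure, then so is the third. To see this, call a module \textsf{negligible} if its degree $q$ part is killed by a finite level shift of size $o(q)$. Negligible modules form a Serre class. Let $V^+\subset V$ be the part with $t>\lambda q$, and regard $V^\infty$ as a constant module. Then $V$ is pure exactly when $V/V^+$ is negligible and $V^+\to(V^\infty)^+$ has negligible kernel and cokernel. These functors of $V$ are exact, so the five lemma modulo negligible modules applies.

Cover $M$ by finitely many convex balls of an auxiliary Riemannian metric. Let $O$ be a nonempty intersection of some of them, and consider the loops in $\Lambda_j$ with $\gamma(0)\in O$. Conjugating by short arcs, lifting to $S^n$ and adding fixed paths gives a homotopy equivalence of this space with $\Omega$. All maps and homotopies involved raise lengths by $O(1)$. So the homology module of this space is pure. By the Mayer--Vietoris sequence and induction on the number of sets in the cover, $H_*(\Lambda_j^t)$ is pure. \qed

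\begin{thebibliography}{CGG2}

\bibitem[An]{An} D. V. Anosov, Geodesics in Finsler geometry. {\it Proc. ICM (Vancouver, 1974)}, Vol. 2, 293--297.

\bibitem[BL]{BL} V. Bangert, Y. Long, The existence of two closed geodesics on every Finsler 2-sphere. {\it Math. Ann.}, {\bf 346}(2010), 335--366.

\bibitem[BMW]{BMW} J. Block, F. Manin, S. Weinberger, Persistent homology of function spaces. arXiv:2505.16907.

\bibitem[Bo]{Bo} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory. {\it Comm. Pure Appl. Math.}, {\bf 9}(1956), 171--206.

\bibitem[Br]{Br} G. E. Bredon, {\it Introduction to Compact Transformation Groups}. Academic Press, 1972.

\bibitem[CDZ]{CDZ} Z. Chen, S. Deng, H. Zhang, Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces. arXiv:2610.21054.

\bibitem[CGG1]{CGG1} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

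\bibitem[CGG2]{CGG2} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

\bibitem[CHHL]{CHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu, Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture. arXiv:2310.07636.

\bibitem[DLiW]{DLiW} H. Duan, H. Liu, W. Wang, The second closed geodesic on Finsler manifolds with $\Z_2$ fundamental group. arXiv:2610.25253.

\bibitem[DLoW]{DLoW} H. Duan, Y. Long, W. Wang, The enhanced common index jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler manifolds. {\it Calc. Var. Partial Differential Equations}, {\bf 55}(2016), Art. 145.

\bibitem[Fr]{Fr} J. Franks, Geodesics on $S^2$ and periodic points of annulus homeomorphisms. {\it Invent. Math.}, {\bf 108}(1992), 403--418.

\bibitem[GGM]{GGM} V. L. Ginzburg, B. Z. G\"urel, L. Macarini, Multiplicity of closed Reeb orbits on prequantization bundles. {\it Israel J. Math.}, {\bf 228}(2018), 407--453.

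\bibitem[GH]{GH} M. Goresky, N. Hingston, Loop products and closed geodesics. {\it Duke Math. J.}, {\bf 150}(2009), 117--209.

\bibitem[GM]{GM} D. Gromoll, W. Meyer, Periodic geodesics on compact Riemannian manifolds. {\it J. Diff. Geom.}, {\bf 3}(1969), 493--510.

\bibitem[GT]{GT} K. Grove, M. Tanaka, On the number of invariant closed geodesics. {\it Acta Math.}, {\bf 140}(1978), 33--48.

\bibitem[HR]{HR} N. Hingston, H.-B. Rademacher, Resonance for loop homology of spheres. {\it J. Diff. Geom.}, {\bf 93}(2013), 133--174.

\bibitem[HZ]{HZ} H. Hofer, E. Zehnder, {\it Symplectic Invariants and Hamiltonian Dynamics}. Birkh\"auser, 1994.

\bibitem[Ka]{Ka} A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems. {\it Izv. Akad. Nauk SSSR Ser. Mat.}, {\bf 37}(1973), 539--576.

\bibitem[LLX]{LLX} H. Liu, Y. Long, Y. Xiao, The existence of two non-contractible closed geodesics on every bumpy Finsler compact space form. {\it Discrete Contin. Dyn. Syst.}, {\bf 38}(2018), 3803--3829.

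\bibitem[LQ]{LQ} H. Liu, L. Qi, Multiplicity of closed geodesics on odd-dimensional bumpy Finsler compact space form. arXiv:2610.27685.

\bibitem[Lo1]{Lo1} Y. Long, {\it Index Theory for Symplectic Paths with Applications}. Birkh\"auser, 2002.

\bibitem[Lo2]{Lo2} Y. Long, Multiplicity and stability of closed geodesics on Finsler 2-spheres. {\it J. Eur. Math. Soc.}, {\bf 8}(2006), 341--353.

\bibitem[Lu]{Lu} G. Lu, Splitting lemmas for the Finsler energy functional on the space of $H^1$-curves. arXiv:1411.3209.

\bibitem[OA]{OA} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere. Preprint, September 2026, github.com/openai/math.

\bibitem[Ra]{Ra} H.-B. Rademacher, {\it Morse-Theorie und geschlossene Geod\"atische}. Bonner Math. Schriften 229, 1992.

\bibitem[RT]{RT} H.-B. Rademacher, I. A. Taimanov, The second closed geodesic, the fundamental group, and generic Finsler metrics. {\it Math. Z.}, {\bf 302}(2022), 629--640.

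\bibitem[Sh]{Sh} E. Shelukhin, On the Hofer--Zehnder conjecture. {\it Ann. of Math.}, {\bf 195}(2022), 775--839.

\bibitem[Zi1]{Zi1} W. Ziller, The free loop space of globally symmetric spaces. {\it Invent. Math.}, {\bf 41}(1977), 1--22.

\bibitem[Zi2]{Zi2} W. Ziller, Geometry of the Katok examples. {\it Ergodic Theory Dynam. Systems}, {\bf 3}(1983), 135--157.

\end{thebibliography}
\end{document}
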